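\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\plog}{\log^{O(1)} n}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\env}{\mathit{env}}
\newcommand{\cell}{\mathit{cell}}
\newcommand{\cost}{\mathit{cost}}
\newcommand{\E}{\mathrm{E}}

\begin{document}

\title{Self-Adjusting Dynamic Nearest Neighbor Search in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We present a self-adjusting data structure for exact nearest neighbor queries in the plane under arbitrary insertions and deletions of sites. It is told nothing about the queries. We compare it with a rival who knows all operations in advance, keeps a linear decision tree, may replace subtrees at any time, and may stop a search as soon as the region reached lies in one cell of the current Voronoi diagram. Suppose that there are $N$ queries and $u$ updates, and that the rival makes $R$ comparisons and creates $\lambda$ tree nodes. Then our expected running time is $O(N+R)+(u+\lambda)\plog$, where $n$ bounds the number of sites. As a corollary, queries from an unknown distribution take $O(\OPT+1)$ amortized expected time, where $\OPT$ is the expected cost of the best linear decision tree for the Voronoi diagram at the time of the query. The distribution may change without notice, at an extra cost of $O(n^\eps)$ per change. The results hold for lower envelopes of arbitrary planes in $\mathbb{R}^3$.
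\end{abstract}

\section{Introduction}

Nearest neighbor search among $n$ sites is one of the oldest uses of planar point location. If the sites never change, a query can be located in their Voronoi diagram in $O(\log n)$ time~\cite{Kirk}. Point location can be made dynamic at logarithmic cost~\cite{Nek}, but this does not settle the case of changing sites, because insertions alone can force $\Omega(\sqrt n)$ amortized changes to the diagram~\cite{ABIL}. Dynamic structures therefore keep the diagram implicit. Agarwal and Matou\v{s}ek~\cite{AM95} obtained $O(\log n)$ query time with $O(n^\eps)$ update time. Chan's structure and its refinements~\cite{Chan10,Chan20,KMRSS} have $O(\log^2 n)$ query time and $O(\log^4 n)$ amortized update time, and a variant answers queries in $O(\log^2 n/\log\log n)$ time~\cite{dBS}. Iacono and Nekrich~\cite{IN} reached $O(\log n)$ query time with polylogarithmic updates when there are no deletions, or when deletion times are known in advance.

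Skewed queries can be answered faster than the worst case allows. For a given query distribution, the usual benchmark is the expected cost OPT of the best linear decision tree. It was matched for faces of constant complexity by Arya et al.~\cite{AMMW} and Iacono~\cite{Iac04}, for connected subdivisions by Collette et al.~\cite{CDILM}, and for general subdivisions by Afshani et al.~\cite{ABC} and Bose et al.~\cite{Odds}.

If no distribution is given, the structure must adjust itself. Iacono and Mulzer~\cite{IM} showed how to process an online query sequence in a triangulation within a constant factor of the best tree for that sequence, plus $O(n)$ time. Cheng and Lau~\cite{CL17} did the same for convex subdivisions. In both results the subdivision is fixed, and so is the competing tree.

Cheng and Lau~\cite{CL20} then combined distribution-sensitivity with updates. Their motivation was to find the nearest server while servers open and close. Given an oracle for a fixed distribution, they maintain a convex subdivision with $O(\OPT)$ expected query time and $O(\log^5 n)$ amortized time per edge update. Since every changed edge is paid for, this solves the motivating problem only if the Voronoi diagram changes slowly, as it does when sites are inserted in random order. They also asked whether the assumption of a fixed distribution can be removed.

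In this paper, we remove both restrictions for nearest neighbor search. Sites are inserted and deleted arbitrarily, and the queries are arbitrary too. Our query time is within a constant factor of that of any linear decision tree, even one that is chosen in hindsight, is restructured over time, and is pruned and relabelled for free after each update. We pay polylogarithmic time for each update and for each node that the competitor creates (Theorem~\ref{thm:main}). It follows that queries from an unknown distribution take $O(\OPT+1)$ amortized expected time, with OPT taken for the sites present at the time of the query. Each unannounced change of distribution adds $O(n^\eps)$ time (Corollary~\ref{cor:main}).

Our bounds are amortized and randomized, and the exponents of the polylogarithmic terms are large. The structure of~\cite{CL20} bounds each query separately and handles all convex subdivisions, so it is not subsumed in those respects.

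\section{Overview}

There are two obstacles. First, one update can change the answer in every region that has been learned, so it is useless to cache answers. Second, any bound of the kind we want implies $O(\log n)$ amortized query time, which the fully dynamic structures cited above do not achieve with polylogarithmic updates.

Section~\ref{sec:main} deals with the first obstacle. Sites are lifted to planes. A cache holds a few of these planes together with artificial planes, called \emph{guards}, that bound groups of uncached planes from below. If the lowest cached plane at the query point is real, it is the answer. If it is a guard, we may split its group. The groups form trees, and the key property is that the guards that can ever dip below the true envelope at a given point belong to one path in each tree, whatever the updates are. Guards are linear, so the misses inside a convex part of a Voronoi cell can be blamed on the vertices of that part. Hence each node of the rival's tree causes only polylogarithmically many splits. A hierarchy of caches then matches the rival up to an additive $O(\log\log n)$ per query, and a small front end removes this term.

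Section~\ref{sec:tree} constructs the trees and their guards. Sections~\ref{sec:levels} and~\ref{sec:update} use the same trees to build the component that overcomes the second obstacle, a fully dynamic structure with logarithmic query time (Theorem~\ref{thm:base}).

We borrow several ideas. The logarithmic method~\cite{BS} with shallow cuttings, deletion counters, reinsertions and the pruning of heavily used planes is Chan's framework~\cite{Chan10}. Iacono and Nekrich~\cite{IN} used planar separators and samples of the larger sets to cascade a nearest neighbor search, and Har-Peled et al.~\cite{HKS} applied separators to levels of planes. Caches of doubly exponential sizes go back to Iacono~\cite{Iac01}, and comparing a large cache with a smaller offline one goes back to Sleator and Tarjan~\cite{ST}. The front end calls the structure of Cheng and Lau~\cite{CL17} and follows their use of inscribed polygons.

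\section{Dynamic nearest neighbor search}
\label{sec:main}

Fix a closed square $B$ whose interior contains all query points. Map a site $p$ to the plane $h_p(x)=\|p\|^2-2\langle p,x\rangle$. The nearest site to $q$ corresponds to the lowest plane at $q$. From now on we maintain an arbitrary set $H$ of distinct nonvertical planes, viewed as affine functions on $B$, so farthest neighbors and power distances are covered as well. Let $\env(x)=\min_{h\in H}h(x)$ and $\cell(h)=\{x\in B: h(x)=\env(x)\}$.

The set $H$ starts empty and never has more than $n$ planes, where $n$ is known and larger than a suitable constant. We assume general position: no four planes present at the same time share a point, and each query has a unique lowest plane. We use the real RAM with random bits, and the sequence of operations does not depend on these bits. Logarithms are to base two, and $b$ denotes the smallest power of two that is at least $\log n$.

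\subsection{The rival}

A \emph{linear decision tree} is a binary tree whose internal nodes test linear inequalities in the query point. The \emph{region} of a node is the closure of the set of points of $B$ that reach it. At depth $d$ this is a convex polygon, possibly degenerate, with at most $d+4$ vertices. A node is \emph{settled} if its region lies in a single cell of the current set $H$. For a query $q$, let $\cost(q)$ be the depth of the first settled node on its search path, or $\log n$ if that is smaller or there is no such node.

A \emph{rival} knows the whole sequence of operations. It holds a linear decision tree and may replace any subtrees between operations. Let $R=\sum_q\cost(q)$, and let $\lambda$ be the total number of nodes in its initial tree and in all replacement subtrees. The rival pays nothing for finding out which nodes are settled or what their answers are. Some charge for new nodes is unavoidable, as the rival could otherwise surround each coming query by a small triangle at depth three. Let $N$ and $u$ be the numbers of queries and updates.

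\subsection{Levels}
\label{sec:interface}

Theorem~\ref{thm:base} gives a structure for up to $M\le n$ planes with $O(\log M+\log\log n)$ query time and $\plog$ expected amortized update time. We keep $H$ in a copy $\mathcal G$ of it with $M=n$. The caches rely on the following description of $\mathcal G$, which is justified in Sections~\ref{sec:tree}--\ref{sec:update}.

Every plane of $H$ is \emph{live} in exactly one of the \emph{levels} $1,\dots,L$, where $L=\lceil\log_b n\rceil$. Level $i$ is \emph{built} from at most $b^i$ planes and is later \emph{emptied}. In between, it gains no planes, and it loses planes only by deletions and \emph{evictions}. An evicted plane is placed in a level anew.

While it exists, a level has a fixed rooted tree of depth at most $\log n$ and degree $\plog$. Each node holds some planes of the level, and a leaf holds $\plog$ of them. Each node other than the root has $\plog$ guards. A node may become \emph{purged}, and it then stays purged. Each point $a\in B$ has a fixed \emph{route}, which is a downward path from the root. Three properties hold.
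\begin{enumerate}
\item[(P1)] Let $h$ be live in the level and lowest in $H$ at a point $q$. Then $h$ is held by all nodes of some root-to-leaf path. None of them is purged, and each one except the root has a guard that is below $h$ at $q$.
\item[(P2)] If a node $\mu$ is not on the route of $a$ and no proper ancestor of $\mu$ is purged, then $g(a)>\env(a)$ for every guard $g$ of $\mu$.
\item[(P3)] The expected number of evictions is $u\plog$. For each $j<L$, the expected number of updates in which a level above $j$ is built or emptied is $(u/b^j)\plog$.
\end{enumerate}

\subsection{Caches}

We keep a cache $C_j$ for each $j\in\{10,20,40,\dots\}$ with $j<L$. For this cache, levels $1,\dots,j$ are \emph{young} and the others are \emph{old}. Some nodes in the trees of the old levels are \emph{open}. A \emph{frontier node} is a node that is not open, whose parent is open, and that has no purged proper ancestor. The cache consists of
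\begin{itemize}
\item the live planes of the young levels,
\item the live planes held by open leaves, and
\item the guards of all frontier nodes.
\end{itemize}

To search $C_j$ with $q$, find its lowest plane at $q$, breaking ties in favor of guards. If this is a plane of $H$, the search is a \emph{hit}. Otherwise it is a \emph{miss}, and it returns a guard of some frontier node $\mu$. After a miss we toss a coin, and with probability $\pi$ we open $\mu$. We call this a \emph{lesson}. The probability $\pi$ is $b^{-\gamma}$ for a constant $\gamma$ fixed in Section~\ref{sec:total}.

The life of $C_j$ is divided into \emph{epochs}. At the start of an epoch, only the roots are open. The epoch ends after $b^j$ lessons, or with an update in which an old level is built or emptied. So $C_j$ always has $b^j\plog$ planes. We store them in a structure from Theorem~\ref{thm:base}, applied with $n^2$ in place of $n$ and created afresh in each epoch. A search takes $O(j\log b)$ time. Its outcome does not depend on the random bits of this structure, so neither do the updates that the structure receives.

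\begin{lemma}
\label{lem:sound}
At every point $q\in B$, the lowest plane of $C_j$ has height at most $\env(q)$. In particular, a hit returns the correct answer.
\end{lemma}
\begin{proof}
Let $h$ be lowest in $H$ at $q$. If $h$ is live in a young level, it is in the cache. Otherwise, consider the path given by (P1). If all its nodes are open, then $h$ is in the cache. If not, the first node that is not open is a frontier node, and one of its guards is below $h$ at $q$.
\end{proof}

\begin{lemma}
\label{lem:blame}
Let $q$ lie in a convex polygon $\rho$ that is contained in one cell. If a search with $q$ returns a guard of $\mu$, then $\mu$ is on the route of some vertex of $\rho$.
\end{lemma}
\begin{proof}
Let $\rho\subseteq\cell(h)$, and let $g$ be the guard returned. By Lemma~\ref{lem:sound}, $g(q)\le h(q)$. As $g-h$ is affine, some vertex $a$ of $\rho$ has $g(a)\le h(a)=\env(a)$. Now apply (P2).
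\end{proof}

The routes do not depend on $h$. This is why the rival may relabel its nodes for free. Call a query $q$ \emph{easy} for $C_j$ if $\cost(q)\le\frac12 j\log b$.

\begin{lemma}
\label{lem:easy}
The expected number of misses of $C_j$ on easy queries is at most $(u+\lambda)\plog+O(N/b^2)$.
\end{lemma}
\begin{proof}
Since $b^j<n$, an easy query lies in the region of a settled node of the rival at depth at most $\frac12 j\log b$. This region has $O(b)$ vertices. Within one epoch the old trees are fixed, there are at most $b$ of them, and a route has $O(b)$ nodes. No node is opened twice in an epoch. So, by Lemma~\ref{lem:blame}, each node of the rival accounts for $O(b^3)$ lessons on easy queries per epoch.

When an epoch starts, the rival has fewer than $2b^{j/2}$ nodes at depth at most $\frac12 j\log b$. Every other node that matters in the epoch is created during it. The nodes that matter in the first epoch are all counted in $\lambda$. If there are $e+1$ epochs, the number of lessons on easy queries is thus
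\[
O\bigl(b^3(\lambda+e\,b^{j/2})\bigr).
\]
The expected number of all lessons is at most $\pi N$. Together with (P3), this gives $\E[e]\le (u/b^j)\plog+\pi N/b^j$. Therefore the expected number of lessons on easy queries is at most $(u+\lambda)\plog+O(\pi Nb^{3-j/2})$. Each miss tosses a fresh coin, so dividing by $\pi$ bounds the expected number of misses on easy queries. Finally, $j\ge10$.
\end{proof}

\subsection{Front end}

Even the smallest cache takes $\Theta(\log\log n)$ time to search. For cheaper queries we use the following theorem of Cheng and Lau~\cite{CL17}. Given a convex subdivision with $Z$ vertices, one can process any online sequence $\sigma$ of point location queries in $O(Z+|\sigma|+\OPT(\sigma))$ time, preprocessing included. Here $\OPT(\sigma)$ is the least number of comparisons that a linear decision tree for the subdivision makes on $\sigma$. A point on an edge may be reported in any incident face.

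Compute the lower envelope of $C_{10}$ over $B$. For each plane $h\in H$ that has a two-dimensional face on it, let $P_h$ be the projection of that face. By Lemma~\ref{lem:sound}, $P_h\subseteq\cell(h)$. Choose a point $y$ in the interior of $P_h$. Shoot rays from $y$ through the vertices of $P_h$ until they reach the boundary of $\cell(h)$, and let $I_h$ be the convex hull of the points reached. Then $P_h\subseteq I_h\subseteq\cell(h)$. A query to $\mathcal G$ decides membership in $\cell(h)$, and it branches only on signs of affine functions of the query point. So parametric search~\cite{AM93,Meg} shoots each ray in $O(\log^2 n)$ time.

The polygons $I_h$ and a triangulation of the rest of $B$ form a convex subdivision $\mathcal F$ with at most $Z=\plog$ vertices. We recompute $\mathcal F$ in $\plog$ time after every update and after every lesson of $C_{10}$. The \emph{front end} is the structure of~\cite{CL17} for $\mathcal F$. It is restarted whenever $\mathcal F$ is recomputed and whenever it has served $Z$ queries.

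A query first goes to the front end. If $I_h$ is reported, we return $h$. Otherwise we search $C_{10},C_{20},\dots$ in turn until there is a hit, and we use $\mathcal G$ if there is none. A query that would hit $C_{10}$ with the plane $h$ lies in the interior of $P_h$, so the front end answers it. Thus every query that reaches $C_{10}$ misses there. Let $m_j$ be the number of misses of $C_j$.

\begin{lemma}
\label{lem:inscribed}
A point of $\cell(h)$ lies strictly beyond the supporting line of at most one edge of $I_h$.
\end{lemma}
\begin{proof}
Let $a\in\cell(h)$ lie strictly beyond the line of an edge $vv'$. The segment $ya$ crosses this line at a point $z$ in the interior of $\cell(h)$. Suppose that $z$ is not in the relative interior of $vv'$. Then one endpoint, say $v$, lies on the segment $zv'$ and differs from $v'$. This puts $v$ in the interior of $\cell(h)$, contrary to the construction. So $ya$ leaves $I_h$ through the relative interior of $vv'$, which determines the edge.
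\end{proof}

\begin{lemma}
\label{lem:front}
If $C_{10}$ receives $\ell$ lessons, the front end takes $O(N+R+m_{10}\log b)+(u+\lambda+\ell)\plog$ time in total.
\end{lemma}
\begin{proof}
A \emph{round} is the run of queries between two restarts. The additive $O(Z)$ terms of all rounds sum to $O(N)+(u+\ell)\plog$. The subdivision $\mathcal F$ has a decision tree of depth $O(\log Z)=O(\log b)$~\cite{Kirk}, so no round takes more than $\plog$ time. This pays for the at most $\lambda$ rounds in which the rival changes its tree.

For any other round, we exhibit a good decision tree for $\mathcal F$. Follow the rival's tree until a settled node or depth $\log b$ is reached. Suppose that we reach a settled node at depth $d$, whose region $\rho$ lies in $\cell(h)$, and that $I_h$ exists. Test the query point against the edges of $I_h$ that have a vertex of $\rho$ strictly beyond them. By Lemma~\ref{lem:inscribed}, there are at most $d+4$ of these. If the point is beyond none of them, report $I_h$. In all other cases, finish with the tree of depth $O(\log b)$.

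This tree spends $O(\log b)$ comparisons on any query. That suffices for the queries that go on to miss $C_{10}$, and for those with $\cost(q)>\log b$. Any remaining query $q$ lies in $I_h$ for its unique lowest plane $h$, and it reaches a settled node whose region lies in $\cell(h)$. It takes $O(\cost(q)+1)$ comparisons.
\end{proof}

\subsection{Total running time}
\label{sec:total}

\begin{theorem}
\label{thm:main}
There is an online data structure that maintains at most $n$ sites in the plane, or at most $n$ planes in $\mathbb{R}^3$, with the following guarantees.
\begin{itemize}
\item Every answer is correct, and the space is $n\plog$.
\item Consider any sequence of $N$ queries and $u$ insertions and deletions, and any rival that has total query cost $R$ and creates $\lambda$ nodes. The expected running time on the sequence is
\[
O(N+R)+(u+\lambda)\plog .
\]
\end{itemize}
\end{theorem}
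\begin{proof}
Correctness follows from Lemma~\ref{lem:sound} and from $I_h\subseteq\cell(h)$. The space bound follows from Theorem~\ref{thm:base} and the sizes of the caches.

Maintaining $\mathcal G$ takes $u\plog$ expected time. Within an epoch, an insertion, deletion or eviction changes $O(1)$ planes of a cache, apart from the guards that leave it because of a purge. We charge the removal of a guard to its insertion. Starting an epoch of $C_j$ takes $b^j\plog$ expected time. By (P3), the epochs that are started by updates cost $u\plog$ in all, and any other epoch is paid for by the $b^j$ lessons before it. A lesson therefore costs $\plog$ amortized expected time, including its share in Lemma~\ref{lem:front}. This bound does not depend on $\pi$. There are at most $b$ caches, so a large enough $\gamma$ makes the expected cost of all lessons $O(N)$.

It remains to count the searches. After a miss of $C_j$, the next search takes $O(j\log b)$ time; this includes a search of $\mathcal G$, which happens only if $2j\ge L$. Every search of $C_{10}$ is a miss. With Lemma~\ref{lem:front}, all searches take
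\[
O\Bigl(N+R+\sum_j m_j\,j\log b\Bigr)+(u+\lambda)\plog
\]
expected time. The values of $j$ for which a query $q$ is not easy satisfy $j\log b<2\cost(q)$ and form a geometric sequence. So the misses on queries that are not easy contribute $O(R)$ to the sum. Since $j\log b=O(b)$, Lemma~\ref{lem:easy} shows that the other misses contribute $(u+\lambda)\plog+O(N)$ in expectation.
\end{proof}

For a distribution $D$, let $\OPT(H,D)$ be the least expected number of comparisons of a linear decision tree that reports a lowest plane of $H$ at every point of $B$.

\begin{corollary}
\label{cor:main}
Fix a constant $\eps>0$. Cut the sequence of operations into $\kappa$ intervals, which are not revealed to the data structure.
\begin{enumerate}
\item[(i)] Suppose that the queries in the $k$-th interval are drawn independently from an unknown distribution $D_k$, and that the updates are arbitrary. For a query $q$, let $H_q$ and $D_q$ be the set of planes and the distribution at that time. The expected running time is
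\[
O\Bigl(\sum_q\bigl(\OPT(H_q,D_q)+1\bigr)+\kappa n^\eps\Bigr)+u\plog .
\]
\item[(ii)] Suppose that the queries are arbitrary and that updates occur only between intervals. Let $\OPT_k$ be the number of comparisons made by the best linear decision tree for the planes and queries of the $k$-th interval. The expected running time is $O(N+\sum_k\OPT_k+\kappa n^\eps)+u\plog$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (i), Lemma~\ref{lem:universal} in the appendix gives a tree with $O(n^{0.8\eps})$ nodes that depends only on $D_k$ and has expected cost $O(\OPT(H,D_k)+1)$ for every $H$. Let the rival use it throughout the $k$-th interval. Apply Theorem~\ref{thm:main} to each outcome of the queries and take expectations. For (ii), let the rival use the best tree of each interval, cut off at depth $\frac\eps2\log n$. It has $O(n^{\eps/2})$ nodes, and the cut increases the cost of a query by a factor $O(1/\eps)$.
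\end{proof}

\section{Separator tree: a single level}
\label{sec:tree}

A plane \emph{conflicts} with a point of $\mathbb{R}^3$ if it passes through or below that point. It conflicts with a triangle if it conflicts with one of its vertices. A triangle \emph{covers} a point if its vertical projection contains that of the point. We use three known results.
\begin{itemize}
\item {\sc Shallow cuttings}~\cite{CT}. For $m$ planes and $1\le k\le m$, one can compute in $O(m\log m)$ time $O(m/k)$ downward triangular prisms, each crossed by $O(k)$ planes, that contain every point having at most $k$ planes strictly below it.
\item {\sc Separators}~\cite{LT}. In a planar graph with $m$ vertices, one can find in $O(m\log m)$ time $O(m/\sqrt t)$ vertices whose removal leaves components of at most $t$ vertices.
\item {\sc Listing}~\cite{Chan20}. Extreme point queries on a dynamic set of at most $n$ points in $\mathbb{R}^3$ can be supported deterministically in $\plog$ amortized time per operation. By deleting answers and reinserting them afterwards, we can list the points that conflict with a given plane in $\plog$ amortized time per query and per point. Dually, we can list the planes that conflict with a given point.
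\end{itemize}

\subsection{Structure definition}

The planes from which a level is built are its \emph{entries}. An evicted plane remains an entry, though no longer a live one, so a plane can be an entry of several levels. An entry may be turned into a \emph{ghost}. This happens when its plane is deleted, and also in a pruning step in Section~\ref{sec:build}. If the plane is live in that level and has not been deleted, it is then evicted. Thus live entries are not ghosts, and entries that are not ghosts belong to $H$.

Let $r=b^8$. Each node $\nu$ of the \emph{separator tree} holds a set $X_\nu$ of entries, and the root holds all of them. Let $m=|X_\nu|$. If $m\le 6r$, then $\nu$ is a leaf.

Otherwise, compute a shallow cutting of $X_\nu$ for $k=\lceil m/r\rceil$. Clip the tops of the prisms to $B$, take the upper hull of their vertices, and triangulate it. This gives a concave surface $\Gamma_\nu$ over $B$ with $O(r)$ vertices. Each vertex conflicts with at most $cm/r$ planes of $X_\nu$, for a constant $c$. Every point over $B$ that conflicts with at most $m/r$ planes of $X_\nu$ is strictly below $\Gamma_\nu$, because it can be raised slightly without gaining a conflict.

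Find a separator of the graph of $\Gamma_\nu$ for $t=r/(2c)$, and add the four vertices over the corners of $B$ to it. The planes of $X_\nu$ that conflict with a separator vertex are \emph{dropped} and evicted. There are $O(\sqrt r)\cdot cm/r=O(m/b^4)$ of them.

Since $\Gamma_\nu$ is concave, the part of it that is on or above a given plane has a convex projection. Hence the vertices that conflict with the plane induce a connected subgraph. If the plane is not dropped, these vertices all lie in one component left by the separator. For each component $\Pi$, create a child of $\nu$ holding the planes of $X_\nu$ that are not dropped and conflict with a vertex of $\Pi$. A plane that conflicts with no vertex goes to no child. The children hold disjoint sets, each of size at most $t\cdot cm/r=m/2$. So the depth is at most $\log n\le b$, and the tree takes $\plog$ time per entry to build.

A node $\nu$ is \emph{purged} as soon as $|X_\nu|/(2r)$ of its entries are ghosts. All live planes in $X_\nu$ are then evicted. These evictions do not create ghosts, so one purge never causes another. As an entry is held by $O(b)$ nodes, we have the following bounds.

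\begin{lemma}
\label{lem:drop}
A tree with at most $b^j$ entries drops $O(b^{j-3})$ planes. Each ghost accounts for $O(rb)=O(b^9)$ evictions, including those made by purges.
\end{lemma}

\subsection{Routes and anchors}

The \emph{route} of a point $a\in B$ starts at the root. At an internal node $\nu$, choose by a fixed rule a triangle of $\Gamma_\nu$ that covers $a$. Its vertices outside the separator are pairwise adjacent, so they lie in one component, and the route continues to the child for that component. If all three vertices are in the separator, the route ends. The route of a point in $\mathbb{R}^3$ is that of its projection.

\begin{lemma}
\label{lem:step}
Let $\nu$ be an internal node, and let $v$ be a point over $B$ whose route contains $\nu$.
\begin{enumerate}
\item[(i)] If $\nu$ is not purged and $v$ conflicts with at most $|X_\nu|/(2r)$ entries that are not ghosts, then $v$ is strictly below $\Gamma_\nu$.
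\item[(ii)] If $v$ is strictly below $\Gamma_\nu$ and conflicts with a live plane $h\in X_\nu$, then the route has a next node, and that node holds $h$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i), $X_\nu$ contains fewer than $|X_\nu|/(2r)$ ghosts, so $v$ has fewer than $|X_\nu|/r$ conflicts in $X_\nu$. In (ii), $h$ conflicts with a vertex of the chosen triangle. Being live, $h$ was not dropped. So this vertex is not in the separator, and $h$ went to the child for its component.
\end{proof}

For $k\ge3$, follow the route of $v$ to its first node with at most $2rk$ entries. This node is the \emph{$k$-anchor} of $v$. If the route ends or meets a purged node earlier, $v$ has no $k$-anchor. Distinct $k$-anchors hold disjoint sets, since neither can be an ancestor of the other. While computing the anchor, we \emph{check} that $v$ is strictly below $\Gamma_\nu$ at each unpurged node $\nu$ with more than $2rk$ entries that we visit. Induction along the route with Lemma~\ref{lem:step} gives the next lemma. Its conclusion persists, because the level gains no live planes.

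\begin{lemma}
\label{lem:anchor}
If $v$ conflicts with at most $k$ entries that are not ghosts, then all checks succeed. If all checks succeed and $v$ conflicts with a live plane $h$ of the level, then $v$ has a $k$-anchor and it holds $h$.
\end{lemma}

\subsection{Guards}

Define a point set $Y_\nu$ for each node. It is empty at the root. If $\mu$ is the child of $\nu$ for the component $\Pi$, then $Y_\mu$ consists of $Y_\nu$ and all vertices of $\Gamma_\nu$ outside $\Pi$. So $Y_\mu$ has $O(rb)$ points, including points over the four corners of $B$. The \emph{guards} of $\mu$ are the planes spanned by the facets of the upper hull of $Y_\mu$. Their lower envelope over $B$ is this hull.

\begin{lemma}
\label{lem:guards}
Properties {\rm (P1)} and {\rm (P2)} hold.
\end{lemma}
\begin{proof}
For $a\in B$, let $\hat a=(a,\env(a))$. By general position, $\hat a$ conflicts with at most three planes of $H$, and hence with at most three entries that are not ghosts. Internal nodes have more than $6r$ entries, so Lemma~\ref{lem:step}(i) applies to $\hat a$ at every unpurged internal node of its route.

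Consider (P1). The plane $h$ conflicts with $\hat q$. Since $h$ is live, no node that holds it is purged. By Lemma~\ref{lem:step}, the route of $q$ continues down to a leaf, and all its nodes hold $h$. Let $\mu$ be one of them other than the root. By construction, a plane of $X_\mu$ conflicts with no point of $Y_\mu$. So $h$ is strictly above the upper hull of $Y_\mu$, and some guard is below $h$ at $q$.

Consider (P2). Let $\nu$ be the last node on the route of $a$ that is an ancestor of $\mu$, and let $\mu'$ be the child of $\nu$ towards $\mu$. Since $\nu$ is not purged, $\hat a$ is strictly below the chosen triangle of $\Gamma_\nu$. The route does not enter $\mu'$, so this triangle has no vertex in the component of $\mu'$. Its vertices therefore belong to $Y_{\mu'}\subseteq Y_\mu$. Hence $\hat a$ is strictly below the upper hull of $Y_\mu$, and so below every guard of $\mu$.
\end{proof}

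\section{Searching all levels together}
\label{sec:levels}

We now describe the structure for at most $M\le n$ planes. It has $L=\max\{1,\lceil\log_b M\rceil\}\le b$ levels. Searching them separately would be too slow. Instead, each level has surfaces at successively finer \emph{scales}, sampled from its own planes and from those of the higher levels. A query passes from one level to the next without going back to a coarser scale.

\subsection{Structure definition}
\label{sec:build}

Level $j$ is built only when all lower levels are empty, and no level is emptied unless all lower levels are. So a level can refer to the higher ones. In what follows, $i$ ranges over the existing levels with $i\ge j$. Let $k(i,s)=20\,b^{i-s+1}$. Let $h_\infty$ be a symbolic horizontal plane that is above all others over $B$ and is never deleted.

We first build the separator tree of level $j$ and a listing structure for its entries that are not ghosts.

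\paragraph*{Surfaces}
We construct nested sets of planes $A_0\subseteq\dots\subseteq A_j$, starting from $A_0=\{h_\infty\}$. Let $G_{j,s}$ be the triangulated lower envelope of $A_s$ over $B$. The \emph{carrier} of a triangle of $G_{j,s}$ is the plane that contains it. For $s=1,\dots,j$, we obtain $A_s$ from $A_{s-1}$ in two steps.
\begin{enumerate}
\item {\sc Prune}. For each $i$, select every triangle of $G_{j,s-1}$ independently with probability $b^{j-i-16}$. Turn every entry of level $i$ that conflicts with a selected triangle into a ghost.
\item {\sc Draw}. For each $i$, draw $b^s$ independent uniform integers from $[1,b^i]$. The entries of level $i$ are numbered from one. Whenever the entry with a drawn number exists and is not a ghost, add its plane. If $s=i=j$, add all entries that are not ghosts instead.
\end{enumerate}
The surface $G_{j,s}$ has $O(b^{s+1})$ triangles. We store its vertices in a listing structure.

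\paragraph*{Anchors and windows}
For each vertex of $G_{j,s}$ and each $i>s$, store its $k(i,s)$-anchor in level $i$. For $s=0$, these anchors are the roots.

Next, for each $s<j$, compute the $k(j,s)$-anchors in level $j$ of the vertices of $G_{j,s+1}$. For a node $\nu$ of level $j$, the \emph{window} $W(\nu,s)$ is the set of triangles of $G_{j,s+1}$ that have a vertex with anchor $\nu$. If a window has more than $b^{15}$ triangles, we evict all live planes in $X_\nu$ and make the window empty. Each window gets a point location structure~\cite{Kirk}, which finds a triangle of the window covering a given point, if there is one, in $O(\log b)$ time.

If any check fails while computing anchors, we abandon the construction and empty all levels. Thus the conclusion of Lemma~\ref{lem:anchor} holds for all anchors in use.

\paragraph*{Spoiling}
When a plane $g\in A_s\setminus A_{s-1}$ is later deleted, every triangle of $G_{j,s-1}$ that conflicts with $g$ is \emph{spoiled}. This means that we list the entries of level $j$ that are not ghosts and conflict with the triangle, and we evict the live ones. The surfaces themselves never change.

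\begin{lemma}
\label{lem:net}
With probability at least $1-n^{-10}$, for all $s$ and $i$, every vertex of $G_{j,s}$ conflicts with at most $k(i,s)$ entries of level $i$ that are not ghosts.
\end{lemma}
\begin{proof}
This is the usual $\eps$-net argument. The claim is trivial for $s=0$. Otherwise, consider the entries of level $i$ that are not ghosts when the draws for $A_s$ are made. They have $O(n^3)$ subsets that consist of the planes strictly below some point. A fixed subset of more than $17b^{i-s+1}$ planes is missed by all draws with probability at most $e^{-17b}\le n^{-17}$. A vertex of $G_{j,s}$ has no drawn plane strictly below it, and at most three entries pass through it. Take a union bound over the subsets and the at most $b^2$ pairs $(s,i)$.
\end{proof}

In the event of Lemma~\ref{lem:net}, no check fails, by Lemma~\ref{lem:anchor} and because $k(j,s+1)\le k(j,s)$.

\subsection{Querying}

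A query $q$ maintains a scale $s$ and a triangle $\Delta$ that covers $q$, belongs to a surface of scale $s$, and has an undeleted carrier. Initially $s=0$ and $\Delta$ lies on $h_\infty$.

We visit the existing levels $i$ in increasing order. At level $i$, we repeat the following while $s<i$. For each $k(i,s)$-anchor $\nu$ in level $i$ that is stored with a vertex of $\Delta$, search $W(\nu,s)$ for a triangle that covers $q$. If one of these at most three searches finds a triangle whose carrier is undeleted, make it the new $\Delta$ and increase $s$ by one. Otherwise, go to the next level.

At the end, we return the plane that is lowest at $q$ among the carriers of all triangles that served as $\Delta$.

\begin{lemma}
\label{lem:alive}
Let $h$ be lowest in $H$ at $q$ and live in level $j$. For every $s\le j$, every triangle of $G_{j,s}$ that covers $q$ has an undeleted carrier and conflicts with $h$.
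\end{lemma}
\begin{proof}
An undeleted carrier is not below $h$ at $q$, so the second claim follows from the first. We prove the first by induction on $s$, the case $s=0$ being clear. Let $g$ carry a triangle of $G_{j,s}$ that covers $q$. If $g\in A_{s-1}$, then $g$ also carries a triangle of $G_{j,s-1}$ that covers $q$, and we are done. Otherwise, take any triangle $\Delta'$ of $G_{j,s-1}$ that covers $q$. The plane $g$ is not above $\Delta'$ at $q$, so it conflicts with $\Delta'$. So does $h$, by induction. Deleting $g$ would have spoiled $\Delta'$ and evicted $h$.
\end{proof}

\begin{lemma}
\label{lem:query}
A query returns a lowest plane in $O(\log M+\log\log n)$ time.
\end{lemma}
\begin{proof}
Each step increases $s$ or $i$, so there are at most $2L$ steps, each taking $O(\log b)$ time.

Let $h$ be lowest at $q$ and live in level $j$. We reach level $j$ with $s<j$. Consider a step at this level. The carrier of $\Delta$ is undeleted, so $h$ conflicts with a vertex of $\Delta$. By Lemma~\ref{lem:anchor}, that vertex has a $k(j,s)$-anchor $\nu$ that holds $h$. By Lemma~\ref{lem:alive}, a triangle of $G_{j,s+1}$ that covers $q$ also has a vertex in conflict with $h$. The $k(j,s)$-anchor of this vertex holds $h$ too, so it is $\nu$. The triangle therefore belongs to $W(\nu,s)$, which was not emptied because $h$ is live. By Lemma~\ref{lem:alive}, any covering triangle that the search finds there has an undeleted carrier. So the step succeeds.

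Thus $\Delta$ eventually belongs to $G_{j,j}$. Since $h\in A_j$, the carrier of $\Delta$ is not above $h$ at $q$. Being undeleted, it is a lowest plane.
\end{proof}

\section{Handling insertions and deletions}
\label{sec:update}

Planes that are waiting for a level are kept in a \emph{pool}. Evicted planes go to the pool, and so do the live planes of a level that is emptied in Step~1 below or after a failed check. The $\tau$-th update has three steps.

\paragraph*{Step 1} Empty every level $j$ for which $\max\{1,b^{j-23}\}$ divides $\tau$. These levels form a prefix. As a result, level $j$ witnesses at most $b^{j-23}$ deletions before it is emptied.

\paragraph*{Step 2} For an insertion, put the new plane in the pool. For a deletion, mark the plane as deleted and remove it from the pool or from the live planes of its level. Turn its at most $L$ entries into ghosts, and carry out the resulting purges and spoiling.

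\paragraph*{Step 3} While the pool is not empty, do the following. Find the smallest $j$ such that the pool and the live planes of levels $1,\dots,j$ together number at most $b^j$. Empty the pool and these levels, and build level $j$ from their planes. The construction may put new planes in the pool.

\medskip

To a construction we attribute the evictions that it makes, the evictions accounted to the ghosts that it creates, all later evictions due to its spoiled triangles, and the planes sent to the pool if it is abandoned.

\begin{lemma}
\label{lem:evict}
Conditioned on everything before it, a construction of level $j$ has $O(b^{j-3})$ expected attributed planes. It takes $b^j\plog$ expected time, including all later spoiling.
\end{lemma}
\begin{proof}
If the event of Lemma~\ref{lem:net} fails, the number of attributed planes and the time are $O(n^4)$, which is negligible in expectation. So we count only the outcomes in which the conflict bounds of that lemma hold. There are four sources of evictions.

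\emph{Dropping.} Lemma~\ref{lem:drop} gives $O(b^{j-3})$.

\emph{Pruning.} Fix $s$ and $i$. The surface $G_{j,s-1}$ has $O(b^s)$ triangles. Each is selected with probability $p=b^{j-i-16}$ and then creates at most $3k(i,s-1)=O(b^{i-s+2})$ ghosts. This is $O(b^{j-14})$ ghosts in expectation. There are at most $b^2$ pairs $(s,i)$, and each ghost accounts for $O(b^9)$ evictions. The total is $O(b^{j-3})$.

\emph{Windows.} Fix $s$. Each of the $O(b^{s+2})$ triangles of $G_{j,s+1}$ is in at most three windows, so $O(b^{s-13})$ windows are too large. Their nodes hold at most $2rk(j,s)=O(b^{j-s+9})$ entries each. Summing over $s$ gives $O(b^{j-3})$.

\emph{Spoiling.} The deletions that occur before Step~1 next empties level $j$ do not depend on the random bits. There are at most $b^{j-23}$ of them. Fix one of these planes, a scale $s$, and an entry of the plane in level $i$. Condition on the construction up to $G_{j,s-1}$, and suppose that the plane conflicts with $x$ of its triangles. The entry survives the pruning with probability at most $(1-p)^x$, and it is then drawn with probability at most $b^{s-i}$. As $x(1-p)^x\le1/p$, the expected number of triangles spoiled on its account is at most $b^{s-j+16}$. For each of them we list $O(b^{j-s+2})$ entries. Over all pairs $(s,i)$, the deletion thus lists $O(b^{20})$ entries in expectation. The total over all deletions is $O(b^{j-3})$.

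Finally, the tree and the surfaces have total size $b^j\plog$. The work is $\plog$ per element of these structures and per item listed, and the listed items were counted above.
\end{proof}

\begin{theorem}
\label{thm:base}
For any $M\le n$, an initially empty set of at most $M$ planes can be maintained in $M\plog$ space with the following guarantees.
\begin{itemize}
\item A lowest plane at any point of $B$ is found in $O(\log M+\log\log n)$ worst-case time, branching only on signs of affine functions of the point.
\item Any sequence of $u$ updates that is independent of the random bits takes $u\plog$ expected time.
\item For $M=n$, properties {\rm (P1)--(P3)} hold.
\end{itemize}
\end{theorem}
\begin{proof}
Level $j$ takes $b^j\plog$ space, and $b^L\le bM$. Queries are covered by Lemma~\ref{lem:query}, and (P1) and (P2) by Lemma~\ref{lem:guards}.

Let $\Phi$ be the sum of $b^{j-1}$ over all constructions, where $j$ is the level being built. By the choice of $j$ in Step~3, at least $b^{j-1}$ planes move to level $j$ from the pool or from lower levels. Between two visits to the pool, a plane makes at most $L\le b$ such moves. Hence $\Phi$ is at most $b$ times the number of visits to the pool.

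Insertions cause at most $u$ visits, and Step~1 causes at most $ub^{24}$. The ghosts created by deletions account for $O(ub^{10})$ visits. Every other visit is attributed to a construction, and by Lemma~\ref{lem:evict} their expected number is $O(\E[\Phi]/b^2)$. Therefore
\[
\E[\Phi]\le O(ub^{25})+O(\E[\Phi]/b).
\]
The same inequality holds when $\Phi$ is restricted to any fixed number of initial constructions, and then both sides are finite. Passing to the limit gives $\E[\Phi]=O(ub^{25})$. By Lemma~\ref{lem:evict}, the expected total time and the expected number of evictions are $u\plog$.

It remains to prove the second part of (P3). Each construction of a level above $j$ contributes at least $b^j$ to $\Phi$. Step~1 empties a level above $j$ in at most $ub^{22}/b^j$ updates. The expected number of abandoned constructions is at most $n^{-10}\,\E[\Phi]$. Each of these three counts is $(u/b^j)\plog$ in expectation.
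\end{proof}

The planes in a cache need not be in general position. To apply the theorem to them, raise each plane symbolically by its own infinitesimal amount, raising guards less than planes of $H$. Then no four planes share a point, the lowest plane at each query point is unique, and ties go to guards as required.

\section{Conclusion}

We gave a fully dynamic structure for planar nearest neighbor search that needs no knowledge of the queries. Its query time is within a constant factor of that of any evolving linear decision tree, up to polylogarithmic charges for updates and for new tree nodes. In particular, it is asymptotically optimal for every unknown query distribution, whatever the order in which sites come and go.

Several questions remain. First, how small can the polylogarithmic charges be? A charge of $O(\log n)$ per node of the rival would be a natural target. Second, can the structure be made deterministic? Randomness is used both in the surfaces and in choosing which misses to learn from. Third, Lemma~\ref{lem:blame} depends on the linearity of the guards, and a different idea seems to be needed for other distance functions.

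\appendix

\section{One tree for all sets of sites}

That a partition tree of the query distribution is nearly optimal is the idea behind the results of Afshani et al.~\cite{ABC} and Bose et al.~\cite{Odds}. We prove the form needed in Corollary~\ref{cor:main}, using Willard's partition~\cite{Wil}. The tree is used only by the rival, so it does not have to be computed.

\begin{lemma}
\label{lem:universal}
Let $D$ be a probability distribution on the interior of $B$, and let $\eps\in(0,1]$ be a constant. There is a linear decision tree with $O(n^{0.8\eps})$ nodes such that, for every $H$, a query $q$ drawn from $D$ has $\E[\cost(q)]=O(\OPT(H,D)+1)$.
\end{lemma}
\begin{proof}
We split the interior of $B$ recursively into relatively open convex \emph{pieces}. A two-dimensional piece is split by two lines. Each open side of the first line contains at most half of its mass. The second line halves the masses on both sides in the same sense; it exists by the ham sandwich theorem for general measures~\cite{CM}. The children are the at most nine nonempty sign classes of the two lines. Each two-dimensional child has at most a quarter of the mass, and any line meets at most three of them. A one-dimensional piece is split into a median point and two open segments. A point is its own only child.

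A line \emph{crosses} a piece if it meets the piece without containing it. Among the descendants $d$ generations below a one-dimensional piece, those crossed by a given line have at most a fraction $2^{-d}$ of its mass. Let $\varphi_d$ be the supremum of this fraction for two-dimensional pieces. Then $\varphi_0\le1$ and $\varphi_d\le\frac34\varphi_{d-1}+2^{1-d}$, which gives $\varphi_d\le5(3/4)^d$.

Fix $H$ and a linear decision tree that reports its lowest planes. Let $\ell(q)$ be the depth of the leaf that $q$ reaches in this tree. Let $\delta(q)$ be the first generation in which the piece containing $q$ lies in one cell. Suppose that $\ell(q)\le d/4$, and that the piece of $q$ in generation $d$ is crossed by none of the lines tested at depth less than $d/4$. Then the whole piece reaches the same leaf as $q$, so $\delta(q)\le d$. There are fewer than $2^{d/4+1}$ such lines. Hence
\[
\Pr[\delta(q)>d]\le\Pr[\ell(q)>d/4]+10\cdot\bigl(\tfrac34\cdot2^{1/4}\bigr)^d .
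\]
Since $\frac34\cdot2^{1/4}<0.9$, summing over $d$ gives $\E[\delta(q)]\le4\,\E[\ell(q)]+O(1)$.

Keep the first $d^*=\lfloor\frac\eps4\log n\rfloor$ generations, and implement each split by at most four inequality tests on any path. The resulting decision tree has $O(9^{d^*})=O(n^{0.8\eps})$ nodes. If $\delta(q)\le d^*$, then $\cost(q)\le4\delta(q)$. Otherwise $\cost(q)\le\log n=O(\delta(q)/\eps)$.
\end{proof}

\end{document}
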